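# Large Maximal Partial Spreads of PG(3,q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** A maximal partial spread of $\mathrm{PG}(3,q)$ that is not a spread has $q^2+1-\delta$ lines for some $\delta\ge1$. Examples with $\delta=q-1$ date from the 1970s, while the lower bounds valid for every prime power have remained of order $\sqrt q$. We regard the uncovered points as a word of a cyclic code of length $\frac{q^4-1}{q-1}$ and obtain two results.

- (i) For every prime power $q$, we have $\delta\ge q/3+1$.
- (ii) For every sufficiently large prime power $q$, we have $\delta\ge q-1$.

Hence the largest size is exactly $q^2-q+2$ for large $q$, in every characteristic. The conjecture of Bruen and Thas therefore fails for only finitely many $q$.

*Keywords: Partial spreads, Cyclic codes, Cayley–Bacharach property*

## I. Introduction

### A. Backgrounds

Let $q$ be a power of a prime $p$. A *partial spread* of $\mathrm{PG}(3,q)$ is a set of pairwise disjoint lines. If it has $q^2+1-\delta$ lines, then $\delta$ is its *deficiency*, and the $\delta(q+1)$ uncovered points are its *holes*. It is a *spread* if $\delta=0$, and it is *maximal* if no line consists of holes.

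Spreads give translation planes of order $q^2$ and optimal codes of $2\times2$ matrices in the rank metric. A basic question is how small a positive deficiency can be for a maximal partial spread.

### B. Known Results

Maximal partial spreads with $\delta=q-1$ exist for all $q>3$, by Bruen [3], Bruen and Thas [4], and Freeman [9]. Bruen and Thas conjectured that no smaller positive deficiency occurs. Heden [11] found a counterexample with $q=7$ and $\delta=5$. This left open the case of large $q$, and for general prime powers even the order of magnitude. Table I lists the main lower bounds known to us.

**TABLE I. Known lower bounds on the deficiency**

| $q$ | Bound | Reference |
|---|---|---|
| arbitrary | $\sqrt q+1$ | [14] |
| large square | $2(\sqrt q+1)$ | [15] |
| $p^3$, $p\ge7$ | $p^2+p+1$ | [15] |
| odd prime | $(q+3)/2$ | [2] |

These bounds rest on the way planes meet the holes: in a plane containing no line of the partial spread, the holes form a blocking set of size $q+\delta$. For nonprime $q$ this approach meets an obstacle, since unions of Baer subgeometries and certain other linear sets have the required plane intersections. Sziklai [16] recently proved that small minimal planar blocking sets of exponent $e$ are linear when $p^e\ge5$. That theorem describes such sections but does not exclude them.

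### C. The contribution of the present paper

Zhu, Sun and Kai [18] studied cyclic codes of length $\frac{q^m-1}{\lambda}$ by passing from an exponent $i$ to $\lambda i$ and reading $q$-adic digits. This turns codewords into forms over $\mathbb F_q$. Lemma 3 below can be stated in similar terms, with $m=4$ and $\lambda=q-1$. It shows that every form of degree $q-1$ sums to zero over the holes. For nonprime $q$ this gives more information than the plane intersections do. From it we derive:

- (i) the bound $\delta\ge q/3+1$ for all $q$ (Theorem 1);
- (ii) the sharp bound $\delta\ge q-1$ for all $q\ge q_0$, where $q_0$ is an absolute constant that we do not compute (Theorem 2).

Section II collects the tools. Sections III and IV prove the two theorems, and Section V states what remains open.

## II. Preliminaries

Forms, curves and surfaces are taken over the algebraic closure $\mathbb F$ of $\mathbb F_q$, and *rational* means defined over $\mathbb F_q$. We write $V(F)$ for a zero set and $h_X$ for the Hilbert function of $X$.

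A curve of degree $e$ has at most $e(q+1)$ rational points. By counting coefficients, any $q^2$ points lie on a surface of degree $O(q^{2/3})$. For a surface $S$ of degree $s$ and $u\ge s-1$,

$$h_S(u)=\sum_{i=0}^{s-1}\binom{u-i+2}{2}\ge\frac{s(u-s+2)^2}{2}.\tag{1}$$

Let $\Lambda$ be the group of integer-valued functions on $\mathrm{PG}(3,q)$ generated by the indicators $1_L$ of lines. For $c=\sum a_L1_L$, put $d=\sum a_L$, and put $c^*(\pi)=\sum_{L\subset\pi}a_L$ for each rational plane $\pi$. We write $c(X)=\sum_{P\in X}c(P)$.

**Lemma 1.** *For $c\in\Lambda$, and for every rational plane $\pi$, point $P$ and line $L$:*

- *(i) $\sum_Pc(P)=\sum_\pi c^*(\pi)=d(q+1)$ and $c(\pi)=d+qc^*(\pi)$;*
- *(ii) $\sum_{\pi\ni P}c^*(\pi)=d+qc(P)$;*
- *(iii) $\sum_{\pi\supset L}c^*(\pi)=c(L)$;*
- *(iv) $\|c^*\|_2=\|c\|_2$.*

*Proof.* Parts (i)–(iii) are linear in $c$ and hold for a single line. Part (iv) holds because two lines have as many common planes as common points. ∎

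By (i), $d$ and $c^*$ depend only on $c$.

From now on, $H$ is the set of holes of a maximal partial spread of deficiency $\delta\ge1$. Subtracting the partial spread from any spread shows that $1_H\in\Lambda$, with $d=\delta$. Every plane contains exactly one line of a spread. Hence $1_H^*$ is the indicator of the planes containing no line of the partial spread. We call these planes *rich*, and we write $j(L)=|L\cap H|$. Lemma 1 gives the following facts.

- There are $\delta(q+1)$ rich planes. Each has $q+\delta$ holes, and every other plane has $\delta$.
- A hole lies on $q+\delta$ rich planes, and any other rational point lies on $\delta$.
- A line $L$ lies on $j(L)$ rich planes. Since $L$ has a point outside $H$, we have $j(L)\le\delta$.

**Lemma 2.** *Let $\delta<q$. An irreducible curve of degree $e$ that is not a rational line contains at most $e(q+1)/2$ holes.*

*Proof.* The curve lies in at most one rational plane. If it has $n$ holes, counting their incidences with rich planes gives $n(q+\delta)\le e\delta(q+1)+n$. Now use $q+\delta-1\ge2\delta$. ∎

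We next pass to a cyclic code. Let $\omega$ be a primitive element of $\mathbb F_{q^4}$ and put $\theta=\omega^{q-1}$. Label the points by $\omega^t$ for $0\le t<\frac{q^4-1}{q-1}$. Then $c$ modulo $p$ is a word, and $\theta^i$ is a zero of this word exactly when $\sum_xc(x)x^{(q-1)i}=0$.

The conjugates $x_k=x^{q^k}$, $0\le k\le3$, form a basis of the linear forms over $\mathbb F$. If $(q-1)i$ has $q$-adic digits $i_0,\dots,i_3$, then $x^{(q-1)i}=\prod x_k^{i_k}$. The next lemma is a classical property of projective geometry codes [6].

**Lemma 3.** *Let $c\in\Lambda$. Then $\theta^i$ is a zero of $c$ whenever the digits of $(q-1)i$ sum to $q-1$. Equivalently, $\sum_Pc(P)f(P)=0$ for every form $f$ of degree $q-1$.*

*Proof.* The sum of $f$ over the line spanned by $a$ and $b$ is $-\sum_{u,v\in\mathbb F_q}f(ua+vb)$. This vanishes because $\deg f<2(q-1)$. ∎

We say that a finite set $\Gamma$ is $\mathrm{CB}(r)$, for Cayley–Bacharach, if there are nonzero weights $w_P$ with $\sum_{P\in\Gamma}w_Pf(P)=0$ for all forms $f$ of degree $r$. Thus $H$ is $\mathrm{CB}(q-1)$. Such a set has the following properties.

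- The set $\Gamma\setminus V(F)$ is $\mathrm{CB}(r-\deg F)$.
- No form of degree at most $r$ vanishes at all but exactly one point of $\Gamma$. In particular, $\Gamma$ is empty or has at least $r+2$ points.
- The forms of degrees $u$ and $r-u$ give orthogonal spaces of functions on $\Gamma$, so

$$h_\Gamma(u)+h_\Gamma(r-u)\le|\Gamma|.\tag{2}$$

The next lemma is a known separation result (compare [5]). We include a proof.

**Lemma 4.** *Let forms $F_1,F_2,F_3$ of degrees $d_1,d_2,d_3$ vanish on a finite set $\Gamma$. Let $P\in\Gamma$ be an isolated point of $V(F_1,F_2,F_3)$. Then some form of degree $d_1+d_2+d_3-3$ vanishes on $\Gamma\setminus\{P\}$ but not at $P$.*

*Proof.* Take an affine chart containing $\Gamma$, and write $F_i(x)-F_i(y)=\sum_ka_{ik}(x,y)(x_k-y_k)$ with $\deg a_{ik}<d_i$. Put $\Delta=\det(a_{ik})$. Let $\mathcal O$ be the local ring of $\mathbb F[y]/(F_1,F_2,F_3)$ at $P$.

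For $P'\in\Gamma$, Cramer's rule gives $\Delta(P',y)(P'_k-y_k)=0$ in $\mathcal O$ for all $k$. Hence $\Delta(P',y)=0$ in $\mathcal O$ when $P'\ne P$. By Wiebe's theorem [17], $\Delta(P,y)$ generates the socle of the Artinian complete intersection $\mathcal O$, so it is nonzero. Choose a linear functional on $\mathcal O$ that is nonzero on this element, and apply it to $\Delta(x,y)$. The resulting polynomial in $x$ is as required. ∎

We also use the theorems of Bézout and Bertini, resolution of surface singularities, the Hodge index theorem, and the following results.

- **(T1)** [13] A constructible set of bounded complexity and dimension $k$ has $O(q^k)$ rational points. If it is an absolutely irreducible variety over $\mathbb F_q$, it has $q^k+O(q^{k-1/2})$.
- **(T2)** [12] A graph on $v$ vertices in which any three vertices have $O(1)$ common neighbours has $O(v^{5/3})$ edges.
- **(T3)** [10] If a finite subset $K=K^{-1}$ of a group satisfies $|KK|<\frac32|K|$, then $KK$ is a subgroup.
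- **(T4)** [7] For fixed $\varepsilon>0$ and large $q$, a subgroup of $\mathrm{PGL}_2(q)$ of order at least $\varepsilon q^2$ contains a Sylow $p$-subgroup. This follows from Dickson's list of subgroups.

## III. The deficiency for arbitrary $q$

Splitting off the lowest $q$-adic digit of each exponent gives equations of low degree for the holes. The construction is the Frobenius root of [1].

**Lemma 5.** *If $\delta<q$, then $H$ is the common zero set in $\mathbb P^3(\mathbb F)$ of some forms of degree at most $\delta$.*

*Proof.* Let $R$ be the product of the equations of the rich planes. Write

$$R=\sum_{0\le i_0,\dots,i_3<q}X_0^{i_0}X_1^{i_1}X_2^{i_2}X_3^{i_3}\,R_{\mathbf i}^{\,q}.$$

Each $R_{\mathbf i}$ is a form of degree at most $\delta(q+1)/q<\delta+1$. All of them vanish at a nonzero vector $v$ if and only if $R$ lies in the ideal $J_v=((X_0-v_0)^q,\dots,(X_3-v_3)^q)$.

Suppose that $v$ does not represent a hole. If the point is rational, it lies on $\delta$ rich planes. If it is not, all rational planes through it contain a common rational line, so at most $\delta$ of them are rich. In both cases $R$ has multiplicity less than $q$ at $v$, and $R\notin J_v$.

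Suppose that $v$ represents a hole. Let $y_1,y_2,y_3$ be independent rational linear forms vanishing at $v$. Every rational line through the hole lies in a rich plane. The product of the rich planes through the hole is therefore a form in $y_1,y_2,y_3$ that vanishes on $\mathbb F_q^3$. Such a form has no monomial with all exponents below $q$, because that monomial would survive reduction modulo the $y_k^q-y_k$. Hence $R\in(y_1^q,y_2^q,y_3^q)\subset J_v$. ∎

**Theorem 1.** *For every prime power $q$, a maximal partial spread of $\mathrm{PG}(3,q)$ that is not a spread has deficiency $\delta\ge q/3+1$.*

*Proof.* We may assume $\delta<q$. By Lemma 5, three general forms of degree $\delta$ vanishing on $H$ have finitely many common zeros. Lemma 4 gives a form of degree $3\delta-3$ vanishing at all holes but one. Since $H$ is $\mathrm{CB}(q-1)$, we get $3\delta-3\ge q$. ∎

**Example 1.** Metsch and Storme [15] described the holes of a possible maximal partial spread of $\mathrm{PG}(3,p^3)$ with deficiency $p^2+p+1$. By Theorem 1, none exists for $p\ge5$. For $q=343$, the bound rises from $57$ to $116$.

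## IV. The deficiency for large $q$

Suppose, for a contradiction, that there is a sequence of maximal partial spreads with $q\to\infty$ and $1\le\delta\le q-2$. Then $|H|<q^2$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. A rational line is *long* if it has at least $3q/4$ holes. We first show that long lines cover almost all holes, and then make this description exact.

### A. Cayley–Bacharach sets and curves

The following lemma is a spatial analogue of a planar result of Ellia and Peskine [8].

**Lemma 6.** *Let $\Gamma\neq\emptyset$ be $\mathrm{CB}(r)$. Suppose that coprime forms $F_1,F_2$ of degrees $s,b$ vanish on $\Gamma$, where $3\le s+b\le r/2$. Then $\Gamma$ lies on a reduced curve $C\subset V(F_1,F_2)$ of degree $e\le sb$ with*

$$|\Gamma|\ge2h_\Gamma(s+b-3)+e(r-2s-2b).$$

*Proof.* Put $t=r-s-b+3$. Let $Z\subset V(F_1,F_2)$ be the common zero set of the forms of degree $t$ vanishing on $\Gamma$.

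Suppose that $P\in\Gamma$ is isolated in $Z$. A general such form $F_3$ then contains no component of $V(F_1,F_2)$ through $P$. Lemma 4 separates $P$ from the rest of $\Gamma$ in degree $r$, which is impossible. So $\Gamma$ lies on the union $C$ of the curves in $Z$, and $h_\Gamma(u)=h_C(u)$ for $u\le t$.

A general plane meets $C$ in $e$ distinct points. They lie in a planar complete intersection of type $(s,b)$, so they impose independent conditions in every degree $u\ge s+b-2$. Thus $h_C(u)-h_C(u-1)\ge e$ for those $u$, and

$$h_\Gamma(t)\ge h_\Gamma(s+b-3)+e(t-s-b+3).$$

Now apply (2) with $u=t$. ∎

**Lemma 7.** *Fix $0<\eta\le1/10$. Let $\Gamma$ be a nonempty $\mathrm{CB}(q-o(q))$ set of at most $q^2$ points. Suppose that each irreducible surface $S$ contains at most $\eta^2q^2\deg S$ of them. Then, for large $q$, $\Gamma$ lies on a reduced curve of degree $e$ with $|\Gamma|\ge(1-3\eta)eq$.*

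*Proof.* Choose a squarefree form $F_1$ of degree $O(q^{2/3})$ vanishing on $\Gamma$, with irreducible factors $E_i$. By (1), there is a form $G_i$ of degree $\sqrt2\eta q+O(q^{2/3})$ that vanishes on $\Gamma\cap V(E_i)$ and is not divisible by $E_i$. Choose the degrees so that $F_2=\sum_iG_iF_1/E_i$ is homogeneous. Then $F_2$ vanishes on $\Gamma$ and is coprime to $F_1$. Apply Lemma 6. ∎

### B. The holes on a surface of bounded degree

Let $S$ be an irreducible surface of fixed degree $s$. We call $S$ *tame* if some family of at most $|H\cap S|/q+o(q)$ long lines covers all but $o(q^2)$ of the holes on $S$. We show that every such $S$ is tame.

This is clear if $S$ has $o(q^2)$ holes. That includes planes, and it includes surfaces that are not rational, whose rational points lie on the intersection with a conjugate surface. It also includes rational cones. Indeed, a generator with $j$ holes lies on $j$ rich planes through the vertex, and each such plane contains at most $s$ generators. So a cone has at most $s(q+\delta)+1$ holes.

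We may therefore assume that $S$ is rational, is neither a plane nor a cone, and contains at least $\varepsilon q^2$ holes for a fixed $\varepsilon>0$. We use the following observation.

> **(R)** For any set $Y$ of $o(q^2)$ points of $S$, some form $F$ of degree $o(q)$ vanishes on $(H\setminus S)\cup Y$ but not on $S$. If $Y=\emptyset$, its degree can be taken to be $O(q^{2/3})$.

To see this, take a form of degree $O(q^{2/3})$ vanishing on $H\setminus S$ and remove all factors that define $S$. Multiply it by a form through $Y$ supplied by (1). The curve $S\cap V(F)$ has $o(q^2)$ rational points.

**Lemma 8.** *A hyperbolic quadric is tame.*

*Proof.* Identify $S$ with $\mathbb P^1\times\mathbb P^1$. Call $\{x\}\times\mathbb P^1$ a row and $\mathbb P^1\times\{y\}$ a column. Forms of degree $r$ restrict onto the forms of bidegree $(r,r)$. Put $W=H\cap S$. We write $\approx$ for equality up to $o(q^2)$ points of $S$, or up to $o(q)$ points of $\mathbb P^1$.

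A rational plane meets $S$ either in a row and a column, or in a conic that is the graph of an element of $\mathrm{PGL}_2(q)$. We call the conic rich if its plane is rich. If a point outside $H$ lies on the row $L$ and the column $L'$, then the number of rich conics through it is at most

$$\delta+1-j(L)-j(L').\tag{3}$$

We first show that there are sets $A,B\subset\mathrm{PG}(1,q)$ with

$$W\approx(A\times B^c)\cup(A^c\times B).\tag{4}$$

Let $A$ index the rows with more than $(q+1)/2$ holes, and subtract these rows from $1_H$. The result lies in $\Lambda$ and takes the values $0,\pm1$. Its support $D$ on $S$ has at most $(q+1)/2$ points in each row.

Take $F$ from (R) with $Y=\emptyset$, and put $f=\deg F$ and $r=q-1-f$. By Lemma 3, $D\setminus V(F)$ is $\mathrm{CB}(r)$. Choose the $k=\lceil q^{5/6}\rceil$ rows that meet $D$ least. Let $w$ be the largest number of points of $D$ in one of them.

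*Case 1. $w\le(\frac12-\eta)q$ for a fixed $\eta>0$.* Counting coefficients gives a nonzero form $G$ of bidegree $(k-f-1,b)$, with $b=w+o(q)$, that vanishes on $D$ in the chosen rows.

Fix any other row, and multiply $G$ by the equations of the remaining $q-k$ rows. The product has bidegree $(r,b)$. So the points of $D\setminus V(FG)$ in the fixed row form a $\mathrm{CB}(r-b)$ set. Since $r-b+2>(q+1)/2$, this set is empty. Thus $D\subset V(FG)$.

At most $w+o(q)$ columns lie in $V(FG)$; let $B$ index them. Every other column meets $V(FG)$ in $o(q)$ points. As $|D|\ge(q+1-k)w$, we obtain $D\approx\mathrm{PG}(1,q)\times B$, which gives (4).

*Case 2. $w=q/2+o(q)$.* Then almost all rows have $q/2+o(q)$ holes. We may assume the same for columns, since otherwise Case 1 applies to them. By (3), almost every point of $S(\mathbb F_q)\setminus H$ lies on $o(q)$ rich conics. Hence only $o(q^4)$ pairs $(x,y)\in W$, $(x',y')\notin W$ lie on a common rich conic.

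The line joining such a pair contains a hole, so it lies in a rich plane. For almost all pairs, this plane must therefore be tangent at $(x,y')$ or at $(x',y)$.

Put $W_x=\{y:(x,y)\in W\}$, and let $T_x$ be the set of $y$ for which the tangent plane at $(x,y)$ is rich. Then $|T_x|=|W_x|$ and

$$\sum_{x,x'}|W_x\setminus T_{x'}|\cdot|W_{x'}^c\setminus T_x|=o(q^4).$$

So almost every pair $(x,x')$ satisfies $W_x\approx T_{x'}$ or $W_{x'}\approx T_x^c$. One of these alternatives holds for at least $(\frac12-o(1))q^2$ pairs. By averaging, there is a set $B'$ of size $q/2+o(q)$ such that $W_x\approx B'$ for at least $q/2-o(q)$ rows.

These rows account for almost all holes in the columns indexed by $B'$. Almost all other rows then have $W_x\approx(B')^c$. This gives (4), with a new choice of $A$.

Now let $|A|/q\to\alpha$ and $|B|/q\to\beta$. If $\alpha$ or $\beta$ is $0$ or $1$, then $W$ is approximately a union of rows or of columns, and $S$ is tame. We suppose that $0<\alpha,\beta<1$ and derive a contradiction.

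Applying (3) on $A\times B$ and on $A^c\times B^c$ shows that $(2-\alpha-\beta)q$ and $(\alpha+\beta)q$ are both at most $\delta+o(q)$. Hence $\alpha+\beta=1$ and $\delta=q-o(q)$. Moreover, almost every point outside the right side of (4) lies on $o(q)$ rich conics, and every point lies on at most $2q$.

There are $|W|$ rich tangent planes, so there are $(2\alpha\beta+o(1))q^2$ rich conics. Almost all of them have only $o(q)$ points outside the right side of (4). Thus at least $\alpha\beta q^2$ elements $\gamma\in\mathrm{PGL}_2(q)$ satisfy $\gamma A\approx B^c$.

Put $K(t)=\{\gamma:|\gamma A\,\triangle\,A|\le t\}$. These sets are symmetric, and $K(t)K(t)\subset K(2t)$. By the previous paragraph, $|K(t_0)|\ge\alpha\beta q^2$ for some $t_0=o(q)$.

By 2-transitivity, $|\gamma A\cap A|$ has mean $(\alpha^2+o(1))q$ and variance $O(q)$ over the group. Chebyshev's inequality gives $|K(t)|\le Cq^2$ whenever $t=o(q)$, with $C$ depending only on $\alpha$. After a bounded number of doublings of $t_0$, we therefore reach a $t=o(q)$ with $|K(2t)|<\frac32|K(t)|$.

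By (T3) and (T4), $K(2t)$ contains a Sylow $p$-subgroup. This subgroup is transitive on $q$ points, so the mean of $|\gamma A\,\triangle\,A|$ over it is $(2\alpha\beta+o(1))q$. This contradicts $t=o(q)$. ∎

**Lemma 9.** *Every irreducible surface of fixed degree is tame.*

*Proof.* By Lemma 8, we may assume that $S$ is not a hyperbolic quadric. Let $\mathcal F$ be the set of rational lines on $S$. It is empty if $s=2$.

Suppose that $s\ge3$. A plane contains at most $s$ lines of $S$. A point lies on at most $s^2$ lines of $S$, because $S$ is irreducible and is not a cone. Three skew lines have at most $2s$ transversals on $S$, since these lie on a quadric. So any three lines of $\mathcal F$ have $O(1)$ common transversals in $\mathcal F$.

Since $|\mathcal F|=O(q)$, (T2) shows that only $O(q^{5/3})$ pairs in $\mathcal F$ meet. By (T1), $|S(\mathbb F_q)|=q^2+o(q^2)$, and hence $|\mathcal F|\le q+o(q)$. The variety of lines on $S$ has dimension at most one, so (T1) gives $|\mathcal F|=\kappa q+O(\sqrt q)$ for an integer $\kappa$. Thus $\kappa\in\{0,1\}$.

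*Case 1. $\kappa=1$.* Apply (R) to the rational points of $S$ on no line of $\mathcal F$, and put $f=\deg F$. Choose $k=o(q)$ with $k\to\infty$ and $0.3k\ge f+|\mathcal F|-q$. Since $s\ge3$, (1) gives a form $G$ of degree $\lfloor0.7k\rfloor$ that vanishes on $k$ lines of $\mathcal F$ but not on $S$.

All but $o(q)$ lines $L\in\mathcal F$ are not contained in $V(FG)$ and meet only $o(q)$ other lines of $\mathcal F$. Such a line either has $o(q)$ holes, or has a hole $P$ lying neither on $V(FG)$ nor on another line of $\mathcal F$.

In the second case, take a plane avoiding $P$ through each of the remaining $|\mathcal F|-k-1$ lines. For the $q-o(q)$ lines skew to $L$, the plane can pass through any prescribed point of $L\setminus\{P\}$. If these planes could cover the other holes of $L$, their product with $FG$ would separate $P$ from the rest of $H$. Its degree would be at most

$$f+0.7k+|\mathcal F|-k-1\le q-1,$$

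which is impossible. Hence $j(L)=q-o(q)$.

The lines of this second kind cover all but $o(q^2)$ holes on $S$, and only $o(q^2)$ pairs of them meet. So $S$ is tame.

*Case 2. $\kappa=0$.* We show that this case does not occur. Apply (R) to the rational points of $S$ that are singular or lie on a line of $\mathcal F$. Then $\Gamma=H\setminus V(F)$ is a nonempty $\mathrm{CB}(r)$ subset of $S$, with $r=q-o(q)$. By Lemma 2, a curve of degree $e$ on $S$ contains at most $e(q+1)/2$ points of $\Gamma$.

Put $n=|\Gamma|$. Let $b$ be the least degree of a form vanishing on $\Gamma$ but not on $S$. Suppose that $b\le(\frac12-\eta)q$ for a fixed $\eta>0$, and apply Lemma 6. By (1) and $e\le sb$,

$$2h_\Gamma(s+b-3)\ge2h_S(b-1)\ge e(b-2s).$$

This gives $n\ge e(r-b-4s)>e(q+1)/2$, which is impossible. So $b\ge q/2-o(q)$, and (1) and (2) give

$$n\ge(s/4-o(1))q^2.\tag{5}$$

For an upper bound, fix $P\in\Gamma$. Each line through $P$ has at most $s-1$ further points of $\Gamma$, and $\sum_{L\ni P}(j(L)-1)=|H|-1$. Therefore

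$$\sum_{P'\in\Gamma\setminus\{P\}}j(PP')\le n+(s-1)|H|.$$

The Cauchy–Schwarz inequality now yields

$$\frac{n^2(q+\delta)^2}{|H|}\le\sum_{\pi\text{ rich}}|\pi\cap\Gamma|^2\le n\bigl(q+\delta+n+(s-1)|H|\bigr).$$

Since $(q+\delta)^2\ge4\delta q$, we get $n\le(\frac{s-1}3+o(1))q^2$. Together with (5) and $n\le|H|<q^2$, this forces

$$s=4,\qquad n=q^2-o(q^2),\qquad\delta=q-o(q).$$

A rich plane has on average $2q-o(q)$ points of $\Gamma$, and never more than $2q$. So almost every rich plane has $2q-o(q)$ of them. By (T1), its quartic section consists of two smooth conics, each with $q-o(q)$ points of $\Gamma$.

Let $\mu(P,P')$ count these conics through two distinct points of $\Gamma$. Summing over ordered pairs, we have $\sum\mu\ge(2-o(1))q^4$, and hence

$$\sum\mu(\mu-1)\ge2\sum(\mu-1)\ge(2-o(1))q^4.$$

Two conics share at most four points. So at least $q^4/7$ ordered pairs of distinct conics on $S$ share two smooth points of $S$.

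By Bertini's theorem, the conics on $S$ form a family of dimension at most two. By (T1), there are then two irreducible two-dimensional families, possibly equal, whose general members share two smooth points of $S$.

Let $C,C'$ be the strict transforms of general members on a resolution of $S$, and let $\Pi$ be the pullback of a plane. Then $\Pi^2=4$, $\Pi\cdot C=\Pi\cdot C'=2$ and $C\cdot C'\ge2$. In each family, general members are numerically equivalent, and infinitely many pass through a general point. Hence $C^2\ge1$ and $C'^2\ge1$. It follows that

$$(C+C')^2\ge6>4=\frac{(\Pi\cdot(C+C'))^2}{\Pi^2},$$

contrary to the Hodge index theorem. ∎

### C. The holes as a combination of lines

**Lemma 10.** *Some family of at most $\delta+o(q)$ long lines covers all but $o(q^2)$ holes.*

*Proof.* Fix a small $\eta>0$. Consider the irreducible surfaces $S_i$ with more than $\eta^2q^2\deg S_i$ holes. Their degrees are bounded, and any two share $O(q)$ rational points, so their number is bounded. Each is tame by Lemma 9.

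The set $\Gamma=H\setminus\bigcup S_i$ is $\mathrm{CB}(q-O(1))$. If it is nonempty, Lemma 7 places it on a curve of degree $e$ with $|\Gamma|\ge(1-3\eta)eq$. Let $a$ of the components of this curve be long lines. By Lemma 2,

$$|\Gamma|\le aq+\tfrac34(e-a)q.$$

Hence $e-a\le12\eta e$. These lines therefore cover all but $O(\eta q^2)$ points of $\Gamma$, and $a\le|\Gamma|/q+O(\eta q)$. Add the lines supplied by the $S_i$, and let $\eta$ tend to zero slowly. ∎

**Lemma 11.** *For large $q$, there are rational lines, not necessarily distinct, such that*

$$1_H=\sum_{i=1}^a1_{L_i}-\sum_{j=1}^b1_{M_j},\qquad b=o(q).$$

*Proof.* No three long lines are concurrent, since their common point would lie on at least $9q/4-3>2q$ rich planes.

Subtract the lines of Lemma 10 from $1_H$. The result $c\in\Lambda$ has values between $-2$ and $1$. It is positive at $o(q^2)$ points, and its sum is at least $-o(q^2)$. So $\|c\|_2^2=o(q^2)$.

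If $|c(L)|\ge0.6(q+1)$ for some line $L$, then adding or subtracting $1_L$ lowers $\|c\|_2^2$ by at least $0.2(q+1)$. After $o(q)$ such steps we reach

$$1_H=\sum_{i=1}^a1_{L_i}-\sum_{j=1}^b1_{M_j}+c.\tag{6}$$

Here $a\le q+o(q)$, $b=o(q)$, $N:=\|c\|_2^2=o(q^2)$, and $|c(L)|<0.6(q+1)$ for every $L$. It remains to prove that $c=0$.

By Lemma 1 and integrality, $\|c^*\|_1\le N$, $\max|c^*|\le\sqrt N$ and $|d|\le N/q$. For $P\in L$, Lemma 1 also gives

$$d+qc(P)-c(L)=\sum_{\pi\ni P,\ \pi\not\supset L}c^*(\pi).\tag{7}$$

Different points of $L$ involve different planes on the right. If $c(P)\ne0$, the left side has absolute value at least $0.3q$. Hence each rational line meets the support of $c$ in $o(q)$ points.

Suppose that any other irreducible curve, of degree $e$, contains $n$ points of the support. Counting as in Lemma 2 gives $n(q-|d|)\le eN+n\sqrt N$. So $n=e\cdot o(q)$, uniformly over all curves.

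The support of $c$ modulo $p$ is $\mathrm{CB}(q-1)$ and has $o(q^2)$ points. If it were nonempty, Lemma 7 with $\eta=1/10$ would contradict these bounds. Thus $p$ divides every value of $c$, and $\|c\|_1\le N/2$.

Let $c_\pm$ be the $\ell^1$-norms of the positive and negative parts of $c$, and let $m_\pm$ be those of $c^*$. Then $c_+-c_-=m_+-m_-=d(q+1)$. Summing (7) over the $q-o(q)$ zeros of $c$ on $L$ gives

$$-c(L)\le\frac{m_-+o(N)}q,\qquad |c(L)|=O(N/q).$$

Taking the inner product of (6) with $c$, we obtain

$$N\le c_++m_-+o(N)=\tfrac12\bigl(\|c\|_1+\|c^*\|_1\bigr)+o(N)\le\tfrac34N+o(N).$$

Hence $N=0$ for large $q$. ∎

**Theorem 2.** *There is a constant $q_0$ such that, for every prime power $q\ge q_0$, a maximal partial spread of $\mathrm{PG}(3,q)$ that is not a spread has at most $q^2-q+2$ lines. This bound is attained.*

*Proof.* The examples are those of [3], [4], [9]. If the bound fails for infinitely many $q$, then Lemma 11 applies. Cancel lines occurring in both sums. We have $a-b=\delta\le q-2$, and $b\ge1$ because $H$ contains no line.

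Every point of each $M_j$ lies on some $L_i$. Hence $a\ge q+1$, $b\ge3$ and $a=q+o(q)$. Choose a set $\mathcal T$ of $q+1$ of the $L_i$, one through each point of $M_1$. Each $M_j$ meets all but $o(q)$ lines of $\mathcal T$.

The $M_j$ are pairwise skew. If $M_1=M_2$, each point of this line would lie on two of the $L_i$, giving $a\ge2q+2$. If $M_1$ and $M_2$ spanned a plane $\pi$, then $\pi$ would contain $q-o(q)$ lines of $\mathcal T$, giving $1_H^*(\pi)>1$. The same argument applies to every pair.

Let $S$ be the hyperbolic quadric having $M_1,M_2,M_3$ as columns. All but $o(q)$ lines of $\mathcal T$ are rows of $S$. Every $M_j$ meets at least three of these rows, so it is also a column.

Let $R_1,\dots,R_k$ be the rows that do not occur among the $L_i$; then $k=o(q)$. Remove one copy of every other row from the $L_i$, and call the remaining lines $L'_1,\dots,L'_t$. Then

$$1_H=1_S-\sum_{u=1}^k1_{R_u}-\sum_{j=1}^b1_{M_j}+\sum_{i=1}^t1_{L'_i},\qquad t=\delta+b+k-q-1\le b+k-3.$$

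No $L'_i$ lies on $S$, for otherwise the right side would be at least $2$ at some point of that line. Each of the $kb$ points $R_u\cap M_j$ must lie on some $L'_i$, and each $L'_i$ meets $S$ in at most two points. Therefore $kb\le2(b+k-3)$, that is,

$$(k-2)(b-2)\le-2.$$

Since $b\ge3$, we have $k\le1$. If $k=1$, each $L'_i$ contains at most one of those points, so $b\le t\le b-2$, which is absurd. If $k=0$, every column other than the $M_j$ consists of holes, contrary to maximality. ∎

**Corollary 1.** *Let $q\ge q_0$. Any set of at least $q^2-q+2$ matrices in $\mathbb F_q^{2\times2}$ with pairwise invertible differences extends to such a set of $q^2$ matrices.*

*Proof.* The graphs of the matrices, together with $\{0\}\times\mathbb F_q^2$, form a partial spread with at least $q^2-q+3$ lines. By Theorem 2, it extends to a spread. Every added line is again the graph of a matrix. ∎

## V. Conclusion

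The holes of a partial spread form a cyclic codeword whose zeros include the exponents of $q$-adic digit sum $q-1$. This gives the bound $\delta\ge q/3+1$ for every $q$, and the sharp bound $\delta\ge q-1$ for all large prime powers. Our proof supplies no explicit value of $q_0$, and Heden's example shows that $q_0>7$. It remains open to list the finitely many $q$ for which the Bruen–Thas bound fails.
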